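# The cop number of a random regular graph is $\Theta(\sqrt n/\log n)$

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every fixed $d\ge3$, we prove that the cop number of a random $d$-regular graph on $n$ vertices is asymptotically almost surely of order $\sqrt n/\log n$. The upper bound improves the $O(\sqrt n)$ bound of Prałat and Wormald. The lower bound improves the $n^{1/2-o(1)}$ bound of Hosseini, Mohar and Gonzalez Hermosillo de la Maza for the largest cop number of a subcubic graph.

## 1. Introduction

In Cops and Robbers on a connected graph $G$, the cops choose their starting vertices and then the robber chooses hers. In each round, every cop moves along an edge or stays, and then the robber does the same. The *cop number* $c(G)$ is the least number of cops that can force some cop to share a vertex with the robber. Meyniel's conjecture states that $c(G)=O(\sqrt n)$ for connected $n$-vertex graphs.

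Let $\mathcal G_{n,d}$ be the uniformly random $d$-regular graph, where $d\ge3$ is fixed and $dn$ is even. "A.a.s." means with probability tending to $1$ as $n\to\infty$.

### Previous results

Prałat and Wormald [7] proved that a.a.s. $c(\mathcal G_{n,d})=O(\sqrt n)$. This was the best known upper bound. Erde's recent proof of the weak Meyniel conjecture [3] includes a general bound in terms of the diameter, which gives $O(\sqrt n\log^2n)$ for these graphs.

In the other direction, Bollobás, Kun and Leader [1] proved that a.a.s.
$$c(G(n,p))\ge (np)^{-2}\,n^{\frac12-\frac{9}{2\log\log(np)}}\qquad\text{when } np\to\infty .$$
Bradshaw, Hosseini, Mohar and Stacho [2] proved that minimum degree $d$ and girth at least $4t+1$ force $c(G)>(d-1)^t/(et)$. Neither result gives the exponent $1/2$ for $\mathcal G_{n,d}$ with $d$ fixed. By applying a degree reduction to $G(n,p)$, Hosseini, Mohar and Gonzalez Hermosillo de la Maza [5] constructed subcubic graphs with cop number at least $n^{1/2-o(1)}$. The loss in their bound exceeds every power of $\log n$.

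These results left open the order of magnitude of $c(\mathcal G_{n,d})$, and in particular whether the Prałat–Wormald bound is tight.

### New results

**Theorem 1.** For every $d\ge3$ there are constants $c_d,C_d>0$ such that a.a.s.
$$c_d\frac{\sqrt n}{\log n}\le c(\mathcal G_{n,d})\le C_d\frac{\sqrt n}{\log n}.$$

In particular, there are connected cubic graphs with cop number $\Omega(\sqrt n/\log n)$, but almost all cubic graphs have cop number $o(\sqrt n)$.

The upper bound follows from a deterministic result. Write $B(S,r)$ for the set of vertices at distance at most $r$ from $S$.

**Theorem 2.** Fix $d\ge3$ and $\alpha>0$. Let $G$ be a connected $n$-vertex graph of maximum degree at most $d$ such that
$$|B(S,r)|\ge\alpha\min\{|S|(d-1)^r,\ n\}\qquad\text{whenever } |S|\le n^{0.6}\text{ and } r\ge0. \tag{1}$$
Then $c(G)=O_{d,\alpha}(\sqrt n/\log n)$.

### Ideas and credit

The lower bound adapts the notion of dangerous vertices from Prałat's proof that almost all $k$-cop-win graphs have a dominating set of size $k$ [6, Theorem 3.1(b)]. There the robber greedily avoids *dangerous* vertices. If there are many of them, one can select witnesses that use fresh edges, and their probabilities multiply to beat a union bound over polynomially many configurations.

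Our count is similar, but runs over trajectories instead of positions. Over $O(\log n)$ rounds, the robber and one cop have only polynomially many joint trajectories. We deduce that a cop can create only $O(\log n)$ dangerous vertices in that time at the robber's horizon, which has size about $\sqrt n$. The robber avoids them using a discounted potential, as in [1, 2].

The upper bound uses randomly placed cops matched to targets, as in [1], and successive teams, as in the work of Prałat and Wormald. We gain the logarithm by reusing cops: when the robber's move makes a target irrelevant, its cop returns home and can be reassigned. An online matching lemma of Feldman, Friedman and Pippenger [4] makes this possible.

### Notation

Put $b=d-1$. Constants may depend on $d$, and in Section 4 also on $\alpha$. We assume that $n$ is large. In a graph of maximum degree at most $d$,
$$|B(S,r)|\le3|S|b^r. \tag{2}$$
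Let $e(U)$ be the number of edges inside $U$, and put $\sigma(U)=e(U)-|U|$. A *lazy walk* may stay at its current vertex. Paths have no repeated vertices. The robber starts at $r_0$ and is at $r_t$ after round $t$.

## 2. Expansion of random regular graphs

We use the pairing model [8]. Each vertex carries $d$ points, and the edges come from a uniformly random perfect matching of the $dn$ points. A specified set of $a$ disjoint pairs appears with probability $\prod_{i=0}^{a-1}(dn-1-2i)^{-1}$.

The resulting multigraph is simple with probability bounded away from zero, and conditioned on being simple it is $\mathcal G_{n,d}$. Hence a.a.s. statements transfer to $\mathcal G_{n,d}$. We also use that $\mathcal G_{n,d}$ is a.a.s. connected [8].

The estimates in this section are of a standard kind; compare [7].

**Lemma 3.** There is a constant $C$ such that a.a.s. the following hold.

- **(a)** $\sigma(U)\le C|U|/\log n$ whenever $|U|\le n^{0.9}$.
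- **(b)** $\sigma(B(S,r))\le C\big(|S|^2b^{2r}/n+|S|\log n\big)$ for all nonempty $S$ and all $r\ge0$.
- **(c)** For all but $o(n)$ vertices $v$, the ball $B(v,\lfloor\frac14\log_bn\rfloor)$ induces a tree.

*Proof.* (a) Let $s\le n^{0.9}$ and $f=\lfloor Cs/\log n\rfloor+1$. The expected number of $s$-sets spanning at least $s+f$ edges is at most
$$(3n/s)^s\,2^{ds}\,(2s/n)^{s+f}\le(6\cdot2^d)^s\,n^{-0.08f}\le2^{-s}n^{-0.04},$$
provided $C$ is large. Now sum over $s$.

(b) Put $N=|S|b^r$. If $N>n/24$, the claim is trivial for large $C$. Otherwise, expose in breadth-first order from $S$ all pairs that have a point in $B(S,r)$. There are at most $3dN$ of them.

Call a pair a *collision* if its second point lies in an already discovered vertex of $B(S,r)$. The number of collisions is $\sigma(B(S,r))+|S|$. Given the past, each pair is a collision with probability at most $3dN/(dn-6dN)\le4N/n$.

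A binomial variable $X$ satisfies $\mathbb P(X\ge a)\le2^{-a}$ for $a\ge6\mathbb EX$. So for large $C$, the claim fails for a given $(S,r)$ with probability at most $n^{-3|S|}$. Take a union bound over $S$ and the $O(\log n)$ relevant radii.

(c) In the same exposure with $S=\{v\}$ and $N\le n^{1/4}$, a collision occurs with probability $O(n^{-1/2})$. Apply Markov's inequality. ∎

**Lemma 4.** For some $\alpha=\alpha(d)>0$, a.a.s. $\mathcal G_{n,d}$ satisfies (1).

*Proof.* If $U'=B(U,1)$, then $e(U')\ge d|U|-e(U)$. Hence
$$|U'|\ge b|U|-\sigma(U)-\sigma(U'). \tag{3}$$
Let $1\le|S|\le n^{0.6}$. Put $N_r=|S|b^r$ and $f_r=|B(S,r)|/N_r$, so that $f_0=1$.

While $N_r\le n^{0.8}$, Lemma 3(a) and (3) give $f_{r+1}\ge(1-O(1/\log n))f_r$. There are $O(\log n)$ such steps. So $f_r\ge\beta$, for a constant $\beta>0$, up to and including the first $r$ with $N_r>n^{0.8}$.

From then on, Lemma 3(b) and (3) give
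$$f_{r+1}\ge f_r-O\big(N_r/n+|S|\log n/N_r\big).$$
Both error terms are geometric in $r$. Their sum over the range $n^{0.8}<N_r\le\eta n$ is $O(\eta)+o(1)$. For a small constant $\eta>0$, we therefore have $f_r\ge\beta/2$ whenever $N_r\le\eta n$. For larger $r$, monotonicity gives $|B(S,r)|\ge\beta\eta n/(2b)$. ∎

## 3. The lower bound

In this section, $h$ is the largest integer with $b^{2h+1}\le n/(20d)$, and $\ell=2h+1$. Thus $h=\Theta(\log n)$ and $b^h=\Theta(\sqrt n)$.

### 3.1. Two trajectories have few short connections

**Lemma 5.** There is a constant $C$ such that a.a.s. the following holds. Let $u_1,\dots,u_w$ and $v_1,\dots,v_w$ be any lazy walks with $w\le h$. Let $H$ be the union of these walks and of all paths of length at most $\ell$ that join $u_t$ to $v_t$ for some $t$. Then every tree contained in $H$ has at most $C\log n$ leaves.

*Proof.* By padding the walks, we may assume $w=h$. Let $H_0$ be their union. Go through $t=1,\dots,h$ in order, adding one at a time any $u_t$–$v_t$ path of length at most $\ell$ that is not yet contained in the current graph.

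The new edges of an added path split into *ears*. An ear is a subpath whose ends lie in the current graph, while its edges and interior vertices do not.

The quantity $\sum_v\max\{\deg(v)-2,0\}$ is at most $4h$ in $H_0$, and each ear increases it by at most $2$. A tree in $H$ has at most $2+\sum_v\max\{\deg_H(v)-2,0\}$ leaves. So it suffices to show that a.a.s. the total number of ears is always less than $J=\lceil C'\log n\rceil$, for a large constant $C'$.

If the number of ears reaches $J$, stop after the path at which this happens. We obtain a *certificate*, consisting of:

- the two walks;
- times $t_1\le\dots\le t_g$, where $g\le J$;
- $g$ corresponding paths, each with at least one ear, and with at least $J$ ears in total.

We regard the walks and paths as sequences of pairs in the pairing model. A certificate has $a=O(\log^2n)$ distinct pairs, so it appears with probability $(1+o(1))(dn)^{-a}$. We therefore count all possible certificates, with a weight factor $1/(dn)$ for each distinct pair.

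**The walks.** At each step, a walk stays or chooses one of $d$ points. If that point is already paired, its partner is determined. Otherwise there are at most $dn$ possible partners, each of weight $1/(dn)$. So the two walks have total weight at most $n^2(d+1)^{2h}$.

**One further path.** Fix the current partial pairing $H'$, which has $O(\log^2n)$ vertices. An *exit* from $v\in V(H')$ is a path $W$ in $H'$ starting at $v$, possibly of length zero, together with an unpaired point at its last vertex. Writing $|W|$ for its length, we have
$$\sum_{\text{exits from }v}b^{-|W|}\le d. \tag{4}$$
Indeed, run a non-backtracking random walk from $v$ and stop it when it first chooses an unpaired point. It produces a given exit with probability $1/(db^{|W|})$, and these events are disjoint.

A $u_t$–$v_t$ path with $k$ ears has the form $W_0E_1W_1\cdots E_kW_k$, where the $E_i$ are ears and the $W_i$ lie in $H'$. Specify it as follows.

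1. Choose an exit from $u_t$ and an exit from $v_t$. These give $W_0$, $W_k$, the first point of $E_1$ and the last point of $E_k$.
2. For each $1\le i<k$, choose the last point of $E_i$, in at most $d|V(H')|$ ways. Then choose an exit from its vertex, which gives $W_i$ and the first point of $E_{i+1}$.
3. Choose the lengths and interiors of the ears.

The ears of length $j$ between two specified points have total weight at most $(ndb)^{j-1}(dn)^{-j}\le b^j/(dn)$. The ear lengths sum to at most $\ell-\sum_i|W_i|$. There are at most $\ell^{k-1}$ choices for the first $k-1$ lengths, and the sum over the last length is geometric. So step 3 contributes at most
$$2\ell^{k-1}\,b^{\,\ell-\sum_i|W_i|}\,(dn)^{-k}.$$
Apply (4) to each of the $k+1$ exits. The paths with $k$ ears then have total weight at most
$$\omega_k=\frac{2db^\ell}{n}\left(\frac{d\ell|V(H')|}{n}\right)^{k-1}.$$
By the choice of $h$, we have $\sum_{k\ge1}2^k\omega_k\le\frac15+o(1)\le\frac14$.

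**Summation.** There are at most $2^{h+g}$ nondecreasing sequences $t_1,\dots,t_g$. The last estimate allowed an extra factor $2$ for each ear, and a certificate has at least $J$ ears. So the total weight of all certificates is at most
$$2^{-J}\,n^2(d+1)^{2h}\sum_{g\ge1}2^{h+g}4^{-g}=2^{-J}n^{O(1)}.$$
This is $o(1)$ when $C'$ is large. ∎

### 3.2. The robber's strategy

Fix a connected $d$-regular graph satisfying Lemmas 3 and 5. Suppose that there are $K\le\varepsilon\sqrt n/\log n$ cops, where $\varepsilon>0$ is a small constant. We may assume that they all start at one vertex, since from there they could walk to any preferred starting position.

After round $t$, the robber holds a tree $T_t\subseteq G$, rooted at $r_t$ and of height at most $h$. We regard $r_{t-1}$ as the parent of the root, where $r_{-1}$ is an arbitrary neighbour of $r_0$.

A vertex $y$ of depth $i<h$ has $b$ *slots*, namely the edges directed from $y$ to its neighbours other than its parent. These slots have depth $i+1$. A slot is *live* if it leads to a child of $y$ in $T_t$, and *dead* otherwise. Put $\lambda=1+1/h$ and
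$$\Phi_t=\sum_{\text{dead slots of }T_t}(\lambda/b)^{\text{depth}}.$$
The robber maintains two conditions.

- **(R1)** A vertex of depth $i$ in $T_t$ is at distance exactly $i$ from $r_t$, and at distance at least $i+2$ from every cop after round $t$.
- **(R2)** $\Phi_t<1$.

Condition (R1) with $i=0$ ensures that she is never caught.

**The start.** By (2), at most $n/2$ vertices lie within distance $2h+1$ of the cops. By Lemma 3(c), she can choose $r_0$ outside this set so that $B(r_0,\lfloor h/2\rfloor)$ induces a tree.

Let $T_0$ be a breadth-first tree of $B(r_0,h)$ with the branch through $r_{-1}$ deleted. Then (R1) holds. By Lemma 3(b) there are $O(\log n)$ dead slots, and all have depth at least $h/2$. Hence $\Phi_0=o(1)$.

**Round $t\ge1$.** Split $\Phi_{t-1}$ among the $b$ slots of the root, assigning to each slot the dead slots at or below it. Some slot receives at most $\Phi_{t-1}/b<\lambda/b$, so this slot is live. The robber moves along it to $r_t$ and keeps the subtree rooted there. All depths drop by one, so the retained dead slots now contribute at most $\Phi_{t-1}/\lambda$.

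Let $S_t=\{r_i:\max(0,t-h)\le i<t\}$. She inspects, one at a time, the slots $yx$ of the vertices $y$ that now have depth $h-1$.

- The slot is a *repeat* if $x\in B(S_t,h)$, or if $x$ is the end of a slot inspected earlier in this round.
- If it is not a repeat and some cop is within distance $h+1$ of $x$, then the slot and the vertex $x$ are *dangerous*.
- Otherwise she adds $x$ as a child of $y$.

This defines $T_t$.

Condition (R1) persists for retained vertices, because their depths drop by one and each cop has moved at most one step. A new vertex is not dangerous and lies outside $B(r_{t-1},h)$, so it also satisfies (R1).

Let $\nu_t$ be the number of repeats and dangerous slots in round $t$. Since $\lambda^h<3$,
$$\Phi_t\le\Phi_{t-1}/\lambda+3b^{-h}\nu_t. \tag{5}$$
The next two claims apply to all rounds constructed so far, including the current one.

**Claim A.** Each round has $O(\log^2n)$ repeats.

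*Proof.* Let $y$ be a vertex whose slots are inspected in round $t$. It is at distance $h$ from $r_{t-1}$. If $t\ge2$, it was added in round $t-1$, so $y\notin B(S_{t-1},h)$. Hence $y$ is at distance exactly $h$ from $S_t$, and its parent is at distance $h-1$ from $S_t$.

Put $U=B(S_t,h+1)$. Choose a breadth-first spanning forest of $G[U]$, with root set $S_t$, such that:

- each such $y$ keeps its parent;
- each inspected $x\notin B(S_t,h)$ is attached through the first slot that reaches it.

No repeat is an edge of this forest. By Lemma 3(b), the number of edges of $G[U]$ outside the forest is $\sigma(U)+|S_t|=O(\log^2n)$. Each edge gives at most two slots. ∎

**Claim B.** Any interval $I$ of at most $h$ rounds has $O(K\log n)$ dangerous slots in total.

*Proof.* Let $T_t^+$ be $T_t$ with the dangerous vertices of round $t$ attached through their slots. Its vertices lie in $B(r_t,h)$.

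The vertices attached in round $t$ are distinct and lie outside $B(S_t,h)$. In particular, for $t\in I$ they lie outside $T_{t-1}$ and outside every earlier $T_i^+$ with $i\in I$. So $F=\bigcup_{t\in I}T_t^+$ is a tree, and the dangerous slots of these rounds end in distinct leaves of $F$.

Fix one cop, and let $v_t$ be his position after round $t$. Suppose that $x$ is dangerous in round $t$ and $\operatorname{dist}(x,v_t)\le h+1$. Follow $T_t^+$ from $r_t$ to $x$, and then follow a shortest path from $x$ to $v_t$. This walk has length at most $\ell$.

The walk is a path. Indeed, if a vertex $y$ of depth $i<h$ on the first part also lay on the second, then $\operatorname{dist}(r_t,x)=h$ and (R1) would give
$$\operatorname{dist}(x,v_t)=\operatorname{dist}(x,y)+\operatorname{dist}(y,v_t)\ge(h-i)+(i+2)=h+2.$$

The robber's walk during $I$, together with the tree paths to all these vertices $x$, forms a subtree of $F$ in which each such $x$ is a leaf. This subtree lies in the graph $H$ of Lemma 5 for the walks $(r_t)_{t\in I}$ and $(v_t)_{t\in I}$. So this cop accounts for $O(\log n)$ dangerous slots. Sum over the cops. ∎

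Now iterate (5), grouping the rounds into blocks of length $h$ counted backwards from $t$. Since $\lambda^h\ge2$, the two claims give
$$\Phi_t\le\Phi_0+3b^{-h}\sum_{j\ge0}2^{-j}\cdot O(K\log n+\log^3n)=O(\varepsilon)+o(1),$$
uniformly in $t$. For small $\varepsilon$ this proves (R2), so the robber can continue forever. This proves the lower bound in Theorem 1. ∎

## 4. The upper bound

By Lemma 4, it remains to prove Theorem 2.

### 4.1. Online allocation

The next lemma is a form of [4, Proposition 1]. We include its proof for completeness.

**Lemma 6.** Let $V$ be finite and let $q,R$ be positive integers. For $x\in V$ let $\Gamma(x)\subseteq V$, and write $\Gamma(X)=\bigcup_{x\in X}\Gamma(x)$. Suppose that $|\Gamma(X)|\ge2q|X|$ whenever $|X|\le2R$.

Let $P\subseteq V$ be initially empty and change by insertions and deletions, always with $|P|\le R$. Then a deterministic online rule maintains pairwise disjoint $q$-element sets $L(x)\subseteq\Gamma(x)$ for $x\in P$, such that $L(x)$ does not change while $x$ remains in $P$.

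*Proof.* Replacing each $x$ by $q$ copies, and $R$ by $qR$, reduces the lemma to $q=1$. Let $U$ be the set of allocated elements. We maintain
$$f(X):=|\Gamma(X)\setminus U|-|X\setminus P|\ge0\qquad\text{for all }|X|\le2R.$$
This holds initially, and a deletion does not decrease $f$.

Suppose that $x$ is to be inserted, so $|P|<R$. Call $X$ *tight* if $|X|\le2R$ and $f(X)=0$. A tight set satisfies $0\ge2|X|-|P|-|X|$, so $|X|<R$. Since $f$ is submodular, the union of two tight sets is tight.

Let $Z$ be the union of all tight sets not containing $x$. Then $Z$ is tight and $f(Z\cup\{x\})\ge0$. So there is some $y\in\Gamma(x)\setminus(U\cup\Gamma(Z))$. Allocate $y$ to $x$.

If $x\in X$, then $f(X)$ is unchanged. If $x\notin X$, then $f(X)$ drops by at most one, and it does not drop if $X$ was tight. ∎

### 4.2. Layers and parameters

Let $G$ satisfy the hypotheses of Theorem 2. In this section, $h$ is the largest integer with $270b^{2h+1}\le n$. Again $h=\Theta(\log n)$ and $b^h=\Theta(\sqrt n)$. Put $m=\lfloor h/2\rfloor$.

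The cops prepare simultaneously for every possible value $z$ of $r_m$. When they move in round $t\le m$, the possible values form the set
$$Z_t=B(r_{t-1},\,m-t+1).$$
These sets decrease with $t$.

For as long as $z$ remains possible, we construct *layers* $A_j(z)$ and *blocked sets* $D_j(z)\subseteq A_j(z)$ by
$$A_0(z)=\{z\},\qquad A_{j+1}(z)=B\big(A_j(z)\setminus D_j(z),\,1\big)\setminus\bigcup_{i\le j}A_i(z).$$
Blocked sets are empty unless specified below. The layers are pairwise disjoint. For $j\ge1$, every vertex of $A_j(z)$ has a neighbour in $A_{j-1}(z)$, so
$$|A_{j+1}(z)|\le b\,|A_j(z)\setminus D_j(z)|. \tag{6}$$

The strategy has stages $s=0,\dots,s_*$, where $s_*=\lceil2\log_b\log n\rceil$. Their durations are
$$\Delta_s=\left\lfloor\frac{h}{10(s+1)^2}\right\rfloor\quad(s<s_*),\qquad\Delta_{s_*}=1.$$
Put $t_0=1$ and $t_{s+1}=t_s+\Delta_s$. Stage $s$ consists of the rounds $t_s\le t<t_{s+1}$. Define
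$$k_s=h+s,\qquad j_s=t_s+k_s-m,\qquad M_s=27b^{h-s+1},\qquad q_s=\lfloor\alpha b^{k_s}/2\rfloor.$$
Round $t_s+i$ of stage $s$ will deal with layer $j_s+i$. For large $n$,
$$t_{s_*}\le h/5,\qquad j_{s+1}=j_s+\Delta_s+1,\qquad h/2\le j_0\le j_{s_*}\le3h/4.$$

Stage $s$ has its own team, with one cop starting at each vertex of a set $Y_s$. That vertex is his *home*, and he waits there until his stage begins. We will choose $Y_0,Y_1,\dots$ before the game so that, for every robber walk,
$$|A_{j_s}(z)|\le3b^{j_s-2s}\qquad\text{for all }z\in Z_{t_s}. \tag{$I_s$}$$
Condition $(I_0)$ follows from (2).

### 4.3. The strategy in one stage

Assume $(I_s)$. For a round $t$ of stage $s$, put
$$Q_t=\bigcup_{z\in Z_t}B\big(A_{j_s}(z),\,t-t_s\big).$$
By (2),
$$|Q_t|\le3b^{m-t+1}\cdot3b^{j_s-2s}\cdot3b^{t-t_s}=M_s.$$

We maintain a set $W_t$ of *wanted* vertices and a counter $\rho_t(x)$ for every vertex $x$. At the start of the stage, the wanted set is empty and all counters are zero.

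Call round $t$ *open* if at most $4M_s$ vertices have $\rho_{t-1}(x)>0$, and *closed* otherwise. Define
$$W_t=\begin{cases}Q_t&\text{if $t$ is open},\\ W_{t-1}\cap Q_t&\text{if $t$ is closed},\end{cases}
\qquad
\rho_t(x)=\begin{cases}\rho_{t-1}(x)+1&\text{if }x\in W_t,\\ \max\{\rho_{t-1}(x)-1,0\}&\text{otherwise}.\end{cases}$$
Let $P_t=W_t\cup\{x:\rho_{t-1}(x)>0\}$. This is the set of vertices whose counters change in round $t$.

**Claim C.** We always have $|P_t|\le5M_s$, and at least half of the rounds of the stage are open.

*Proof.* In an open round, $|P_t|\le M_s+4M_s$. In a closed round, $P_t\subseteq P_{t-1}$. This proves the first assertion.

There are at most $M_s\Delta_s$ counter increments during the stage, and no more decrements than increments. Hence $\sum_t|P_t|\le2M_s\Delta_s$. Each closed round contributes more than $4M_s$ to this sum. ∎

If $|X|\le10M_s$, then $|X|\le n^{0.6}$ and $|X|b^{k_s}\le n$. So (1) gives $|B(X,k_s)|\ge2q_s|X|$. Apply Lemma 6 to the sets $P_t$, with
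$$\Gamma(x)=B(x,k_s),\qquad q=q_s,\qquad R=5M_s,$$
performing deletions before insertions in each round. We obtain disjoint sets $L(x)$ for $x\in P_t$.

Note that $Q_t$, $W_t$, the open rounds and the allocation all depend only on $r_0,\dots,r_{t-1}$ and $Y_0,\dots,Y_{s-1}$. **They do not depend on $Y_s$.**

**Moving the cops.** Suppose that a cop of team $s$ has home $y\in L(x)$, where $x\in P_t$. In round $t$ he moves to the vertex at distance $\min\{\rho_t(x),\operatorname{dist}(y,x)\}$ from $y$ on a fixed shortest $y$–$x$ path. The other cops of the team stay at home.

These moves are legal. Counters change by at most one per round, and $L(x)$ is allocated or released only when the counter of $x$ is zero.

After the last round of the stage, each cop assigned to a vertex that is still wanted continues to that vertex and stays there forever.

**Blocked sets.** If $t=t_s+i$ is open and $z\in Z_t$, then
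$$A_{j_s+i}(z)\subseteq B(A_{j_s}(z),i)\subseteq W_t.$$
In this case define
$$D_{j_s+i}(z)=\{x\in A_{j_s+i}(z):L(x)\cap Y_s\ne\varnothing\}.$$

The definitions of $Q_t$ and $W_t$ give the following persistence property.

**(P)** Suppose that $z$ is still possible in the last round of the stage and that round $t_s+i$ is open. Then every $x\in B(A_{j_s}(z),i)$ is wanted from round $t_s+i$ to the end of the stage. In particular, $L(x)$ is unchanged during that time.

Now take $z=r_m$ and $x\in D_j(z)$, where $j=j_s+i$. By (P), some cop moves towards $x$ without interruption from round $t_s+i$ onwards. He needs at most $k_s$ moves, and $t_s+i+k_s=m+j$. Therefore
$$\text{every vertex of }D_j(r_m)\text{ is permanently occupied from round }m+j-1\text{ on}. \tag{7}$$

### 4.4. Choosing the homes

Suppose that $Y_0,\dots,Y_{s-1}$ have been fixed and that $(I_s)$ holds for every robber walk. There are at most $n(d+1)^m\le n^2$ lazy walks $r_0,\dots,r_m$.

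**Stages $s<s_*$.** Put $\pi_s=8\log b/\Delta_s$. Uniformly in $s$, we have $\pi_s=o(1)$ and $\pi_s=\Omega(1/\log n)$. Put each vertex in $Y_s$ independently with probability $p_s$, where
$$1-(1-p_s)^{q_s}=\pi_s.$$
Then $p_s\le2\pi_s/q_s$.

Fix a robber walk and a vertex $z\in Z_{t_{s+1}}$. Let $X$ be the union of the sets $B(A_{j_s}(z),i)$ over the open rounds $t_s+i$. By (P), all vertices of $X$ are wanted in the last round of the stage, and their sets $L(x)$ in that round are the ones used to define the blocked sets for $z$.

These sets are disjoint and do not depend on $Y_s$. So the events $L(x)\cap Y_s\ne\varnothing$, for $x\in X$, are independent, and each has probability $\pi_s$.

Reveal these events layer by layer. The layers are disjoint, and each is determined by the events revealed before it. Hence, for the layer $j$ of an open round, the conditional distribution of $|D_j(z)|$ is $\operatorname{Bin}(|A_j(z)|,\pi_s)$. By Chernoff's bound, with probability $1-\exp(-\Omega(n^{0.1}/\log n))$ every such layer satisfies
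$$|A_j(z)|<n^{0.1}\qquad\text{or}\qquad|D_j(z)|\ge\tfrac12\pi_s|A_j(z)|. \tag{8}$$
By a union bound, with probability $1-o(1)$ this holds for all walks and all $z$.

We check that (8) implies $(I_{s+1})$. By (6), the sequence $a_j=|A_j(z)|/b^j$ is nonincreasing for $j\ge1$. If the first alternative in (8) ever occurs, then
$$a_{j_{s+1}}\le n^{0.1}b^{-h/2}=O(n^{-0.15}).$$
This is at most $3b^{-2(s+1)}$, because $b^{2s_*}=O(\log^4n)$. Otherwise, (6), Claim C and $(I_s)$ give
$$a_{j_{s+1}}\le3b^{-2s}(1-\pi_s/2)^{\Delta_s/2}\le3b^{-2s}\exp(-\pi_s\Delta_s/4)=3b^{-2(s+1)}.$$

By Markov's inequality, $|Y_s|\le2np_s$ with probability at least $1/2$. So we can fix $Y_s$ such that $(I_{s+1})$ holds for every robber walk and
$$|Y_s|=O\!\left(\frac{n}{q_s\Delta_s}\right)=O\!\left(\frac{(s+1)^2}{b^s}\cdot\frac{\sqrt n}{\log n}\right). \tag{9}$$

**The last stage.** Its single round is open. Put each vertex in $Y_{s_*}$ independently with probability $10\log n/q_{s_*}$. A given set $L(x)$ then misses $Y_{s_*}$ with probability at most $n^{-10}$.

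By a union bound and Markov's inequality, we can fix $Y_{s_*}$ so that, for every robber walk,
$$D_{j_{s_*}}(z)=A_{j_{s_*}}(z)\qquad\text{for all }z\in Z_{t_{s_*}}, \tag{10}$$
and
$$|Y_{s_*}|=O\!\left(\frac{n\log n}{b^{h+s_*}}\right)=O\!\left(\frac{\sqrt n}{\log n}\right). \tag{11}$$

### 4.5. Capture

Let $z=r_m$. We claim that, for as long as the robber is not caught,
$$r_{m+i}\in\bigcup_{j\le i}\big(A_j(z)\setminus D_j(z)\big).$$
This is clear for $i=0$. If it holds for $i$, then the definition of the layers puts $r_{m+i+1}$ in some $A_j(z)$ with $j\le i+1$. By (7), every vertex of $D_j(z)$ is already occupied by then. This proves the claim.

By (10), all layers beyond $j_{s_*}$ are empty. So the robber is confined forever to $B(z,j_{s_*})$, which has at most $3b^{3h/4}=O(n^{3/8})$ vertices. Since $G$ is connected, a reserve team of that many cops can walk to this ball and occupy all of it. This catches her.

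The series $\sum_s(s+1)^2b^{-s}$ converges. By (9) and (11), the total number of cops is therefore $O(\sqrt n/\log n)$. This proves Theorem 2 and completes the proof of Theorem 1. ∎
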